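\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\fp}{\operatorname{f.p.}}

\begin{document}

\begin{center}
{\Large\bf Gap probability for the sine kernel in any dimension
and uniform asymptotics of Bessel-kernel determinants}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

\noindent{\bf Abstract.}
We extend Dyson's formula for the sine-kernel determinant, constant term included, from a large interval to a large ball in $\mathbb R^d$. This determinant is the probability that a ball of radius $s$ contains no particle of the free Fermi gas. For $d\ge2$ its leading term had been found in the physics literature. We prove a complete asymptotic expansion in every dimension. It involves powers of $s^{1/3}$, whose coefficients are integrals related to the Tracy--Widom distribution. For even $d$ the constant term is the logarithm of a zeta-regularized determinant on the sphere $S^{d+1}$; in the plane it equals $\zeta(3)/(4\pi^2)$. The proof rests on expansions of the Bessel-kernel determinant which are uniform in the order of the Bessel function.

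\section{Introduction}

Let $K$ be the projection in $L^2(\mathbb R^d)$ with kernel
\[
K({\bf x},{\bf y})=\frac1{(2\pi)^d}\int_{|\xi|<1}e^{i\xi\cdot({\bf x}-{\bf y})}d\xi ,
\]
and consider its Fredholm determinant on the ball of radius $s$,
\[
\Delta_d(s)=\det(I-K)_{L^2(|{\bf x}|<s)} .
\]
The determinantal process with kernel $K$ describes the ground state of free fermions, and $\Delta_d(s)$ is the probability that the ball is empty. For $d=1$ the kernel is $\sin(x-y)/(\pi(x-y))$, and $\Delta_1(s)$ is the probability of a gap of length $2s$ in the bulk of the Gaussian Unitary Ensemble. In that case
\be\label{dyson}
\ln\Delta_1(s)=-\frac{s^2}2-\frac14\ln s+c_1+O(1/s),\qquad
c_1=\frac1{12}\ln2+3\zeta'(-1).
\ee

Formula (\ref{dyson}) was conjectured by Dyson \cite{Dy}. Widom \cite{W} proved the first term, and Deift, Its, and Zhou \cite{DIZ} proved all terms of the expansion except the constant. The constant was established by Krasovsky \cite{K} and by Ehrhardt \cite{E1}; see also \cite{DIKZ}. The result has since been extended to two intervals by Fahs and Krasovsky \cite{FK}, and to all $\beta$-ensembles by Liu and Zhang \cite{LZ} and by Xu \cite{X}. All these extensions are one-dimensional.

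Much less is known for $d\ge2$. The Widom--Sobolev formula \cite{So} for ${\rm tr}\,f(K)$ does not apply, since $f(t)=\ln(1-t)$ is unbounded. Torquato, Scardicchio, and Zachary \cite{TSZ} conjectured that $-\ln\Delta_d(s)$ grows like $s^{d+1}$. Gouraud, Le Doussal, and Schehr \cite{GLS} derived the product formula (\ref{prod}) below, and obtained the coefficient of $s^{d+1}$ from it by a large deviation argument. We are not aware of a proof of any further term. Here we obtain all of them.

Let $F$ be the Tracy--Widom distribution function of the unitary ensemble \cite{TWA}, and set
\[
I_0=\int_0^\infty\ln F(x)\,dx+\int_{-\infty}^0\Big(\ln F(x)+\frac{|x|^3}{12}+\frac18\ln|x|-\chi\Big)dx,
\qquad \chi=\frac{\ln2}{24}+\zeta'(-1).
\]
Let $m^{(d)}_l$ be the dimension of the space of spherical harmonics of degree $l$ on $S^{d-1}$, and let
\[
Z_d(z)=\sum_{l=0}^\infty m^{(d+2)}_l\,(l+d/2)^{-z}.
\]
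This is the zeta function of the operator $(-\nabla^2+d^2/4)^{1/2}$ on $S^{d+1}$. It is a finite combination of Hurwitz zeta functions, and we continue it analytically. Write $H_n=1+1/2+\dots+1/n$.

\begin{theorem}
For every $d\ge1$, the function $\ln\Delta_d(s)$ has a complete asymptotic expansion as $s\to\infty$ in the functions $s^{j/3}$ and $s^j\ln s$, $j\in\mathbb Z$. For $d=1$ it begins with (\ref{dyson}). For $d\ge2$ it is the sum of the series (\ref{S1}), (\ref{S2}), (\ref{S3}), and has the form
\be\label{main}
\begin{split}
\ln\Delta_d(s)={}&-\frac{2s^{d+1}}{(d+1)^2\,d!}
+\frac{s^{d-1}}{(d-1)!}\Big(-\frac{\ln s}6+2\zeta'(-1)+\frac{H_{d-1}}4+\frac{d-2}{12(d-1)}\Big)\\
&+\frac{2^{2/3}I_0}{(d-2)!}\,s^{d-5/3}+\dots+b_d\ln s+c_d+O(s^{-1/3}),
\end{split}
\ee
where the dots stand for finitely many growing terms, each $O(s^{d-7/3})$. If $d$ is even, then
\be\label{even}
b_d=0,\qquad c_d=-Z_d'(0).
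\ee
If $d\ge3$ is odd, then $b_d$ and $c_d$ are given by (\ref{odd}), and $b_d$ is rational.
\end{theorem}

In the plane the theorem reads
\[
\ln\Delta_2(s)=-\frac{s^3}9-\frac s6\ln s+\Big(\frac14+2\zeta'(-1)\Big)s+2^{2/3}I_0\,s^{1/3}
+\frac{\zeta(3)}{4\pi^2}+O(s^{-1/3}).
\]
In four dimensions $c_4=-\zeta(3)/(48\pi^2)-\zeta(5)/(16\pi^4)$. Dyson's constant has a similar form: $c_1=-Z_1'(0)+2\zeta'(-1)$. For odd $d\ge3$ the constant also contains Painlev\'e II integrals, which we are not able to evaluate in closed form. For example,
\be\label{three}
b_3=\frac{29}{960},\qquad
c_3=\frac{7\zeta'(-3)+\zeta'(-1)}{24}+\frac{17}{1440}\ln2+\frac{679}{7680}+I_2 .
\ee
Here $I_j$ is the constant term, as $R\to\infty$, of $\int_{-R}^\infty u_j(x)dx$, with $u_j$ as in Theorem 2.

The proof starts from separation of variables, as in \cite{Sl,GLS}. On spherical harmonics of degree $l$, the Fourier transform reduces to the Hankel transform of order $l+d/2-1$. Therefore
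\be\label{prod}
\ln\Delta_d(s)=\sum_{l=0}^\infty m^{(d)}_l\ln D_{l+d/2-1}(s),
\ee
where
\[
D_\nu(s)=\det(I-K_\nu)_{L^2(0,s)},\qquad
K_\nu(x,y)=\sqrt{xy}\int_0^1J_\nu(xt)J_\nu(yt)\,t\,dt .
\]
For fixed $\nu$, the asymptotics of $D_\nu(s)$ were conjectured by Tracy and Widom \cite{TW} and proved, with the constant, in \cite{E2,DKV}. For integer $\nu$, $D_\nu$ is a Toeplitz determinant, which Baik, Buckingham, and DiFranco \cite{BBD} estimated through the constant term with $\nu$ close to $s$. For $\nu-s=O(s^{1/3})$, Borodin and Forrester \cite{BF} proved convergence of $D_\nu$ to $F$, and Bornemann \cite{Bo} found the corrections. The sum (\ref{prod}) contains about $s^{d-1}$ significant terms, counted with multiplicity. We therefore need expansions to all orders, in overlapping ranges which cover all $\nu$.

Let $G$ be the Barnes function, and put
\[
g(\nu)=\ln\frac{G(1+\nu)}{(2\pi)^{\nu/2}},\qquad r=\frac\nu s,\qquad
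h=(2\nu^2)^{-1/3},\qquad x=\frac{\ln r}h .
\]

\begin{theorem}
There are rational functions $f_j$, $j\ge2$, and smooth functions $u_j$, $j\ge0$, with
\[
f_2(r)=\frac{3r^3}{128(1-r)^3},\qquad u_0=\ln F,
\]
such that the following holds for every $M\ge1$. Uniformly for $1/2\le\nu<s$ with $X=s(1-r)^{3/2}$ sufficiently large,
\be\label{outer}
\begin{split}
\ln D_\nu(s)={}&-\frac{s^2}4+\nu s-\frac{\nu^2}2\ln s+g(\nu)-\frac18\ln(1-r)\\
&+\sum_{j=2}^M\nu^{2-2j}f_j(r)+O(rX^{-2M}).
\end{split}
\ee
Uniformly for large $\nu$,
\begin{align}
\ln D_\nu(s)&=\sum_{j=0}^{M}h^ju_j(x)+O\big(h^{M+1}(1+|x|)^{M+4}\big),&&|x|\le h^{-1/4},\label{inner}\\
\ln D_\nu(s)&=O(e^{-2x}),&&x\ge0.\label{tail}
\end{align}
The function $f_j$ is $O(r^{2j-1})$ at $r=0$, and its only pole is $r=1$, of order at most $3j-3$. The function $u_j$ decays rapidly at $+\infty$. At $-\infty$ it has an expansion in integer powers of $x$, together with $\ln|x|$ and $x\ln|x|$. Both statements about $u_j$ may be differentiated.
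\end{theorem}

\noindent{\bf Remark.}
The proof uses the maximum principle for a Painlev\'e equation, and no Riemann--Hilbert analysis. The known constants $c_1$, $g(\nu)$, and $\chi$ (for the last see \cite{DIK,BBD}) are not assumed; they come out of the argument.

\medskip
Theorem 2 is proved in Section 2, where $f_j$ and $u_j$ are constructed recursively. In Section 3 we carry out the summation in (\ref{prod}).

\section{Asymptotics of Bessel-kernel determinants}

In this section $\nu\ge1/2$ unless stated otherwise, so that $h\le2^{1/3}$. Positive constants $c,C$ do not depend on $\nu$ or $s$. We put $\tau=\ln r=hx$, and a prime denotes $d/d\tau=-s\,d/ds$ at fixed $\nu$.

We use two known results. The first is due to Tracy and Widom \cite{TW}. We have $D_0(s)=e^{-s^2/4}$, and for $\gamma>0$ and small $s$,
\be\label{TW}
\ln\det(I-\gamma K_\nu)=-\int_0^st\ln(s/t)\,q(t)^2dt,\qquad
q(s)\sim\frac{\sqrt\gamma\,(s/2)^\nu}{\Gamma(1+\nu)},\quad s\to0,
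\ee
where $q=\sin\phi$ and
\be\label{ode}
\phi''=\nu^2\Phi(\phi,\tau),\qquad
\Phi(\phi,\tau)=\sin\phi\cos\phi\,\big(\cos^{-4}\phi-e^{-2\tau}\big).
\ee
(The variable called $s$ in \cite{TW} is our $s^2$.) Since $\Phi=\phi(1+O(\phi^2+e^{-2\tau}))$, a solution which tends to $0$ as $\tau\to+\infty$ is determined by $\lim e^{\nu\tau}\phi$. This limit exists and is finite.

To state the second result, let $\mathcal S^a$ be the class of smooth functions on $\mathbb R$ which decay rapidly at $+\infty$ together with all derivatives, and have a termwise differentiable expansion $\sum_{k\ge0}a_k|x|^{a-3k}$ at $-\infty$. The equation $y_{xx}=xy+2y^3$ has a positive solution $y_0\in\mathcal S^{1/2}$ with $y_0\sim\sqrt{|x|/2}$ at $-\infty$ \cite{HM,DZ}, and $\ln F(x)=-\int_x^\infty(t-x)y_0(t)^2dt$ \cite{TWA}.

Equation (\ref{ode}) has two monotonicity properties. First, $\Phi(\phi,\tau)/\phi$ is strictly increasing in $\phi\in(0,\pi/2)$, which allows comparison arguments of Brezis--Oswald type \cite{BO}. Second, $v=\ln\tan\phi$ satisfies
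\be\label{veq}
v''=(v')^2\tanh v+\nu^2\big[(1+e^{2v})^2-e^{-2\tau}\big],
\ee
and the right-hand side increases with $v$ when $v'$ is fixed.

\begin{lemma}\label{crude}
For $\gamma=1$, the solution $\phi$ exists for all $\tau$, takes values in $(0,\pi/2)$, and (\ref{TW}) holds for all $s>0$. Moreover,
\be\label{bounds}
\tan^2\phi\le C\big((r^{-1}-1)_++h\big),\qquad\text{and}\qquad
\tan^2\phi\ge c\,(r^{-1}-1)\quad\text{if }x\le-9 .
\ee
\end{lemma}

\noindent{\it Proof.}
We first prove (\ref{bounds}) at a point $\tau_0=hx_0$, for any solution on $|\tau-\tau_0|\le h$ with values in $(0,\pi/2)$.

Let $b=1-(\tau-\tau_0)^2/h^2$. At a maximum of $be^v$ we have
\[
v''+(v')^2\le-b''/b+2(b'/b)^2\le10/(hb)^2 .
\]
Since $\nu^{-2}=2h^3$, equation (\ref{veq}) gives $(1+e^{2v})^2\le e^{-2\tau}+20h/b^2$ at that point. Hence $\tan^2\phi(\tau_0)\le(e^{h-\tau_0}-1)_++10h$, which is the upper bound.

For the lower bound let $x_0\le-9$, and define
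\[
\Lambda=e^{-2(\tau_0+h)},\qquad \cos^{-4}\phi_*=\frac{1+\Lambda}2,\qquad
\psi(\tau)=\phi_*\cos\frac{\pi(\tau-\tau_0)}{2h}.
\]
For $|\tau-\tau_0|<h$,
\[
\frac{\Phi(\psi,\tau)}\psi\le-\frac{\Lambda-1}{\pi\Lambda^{1/4}}\le-\frac{\ln\Lambda}\pi
\le-\frac{16h}\pi<-\frac{\pi^2h}2=\frac{\psi''}{\nu^2\psi}.
\]
Thus $\psi$ is a subsolution. At a maximum of $\psi/\phi$ we have $\psi''/\psi\le\phi''/\phi$, so by monotonicity this maximum is at most $1$. Therefore
\[
\tan^2\phi(\tau_0)\ge\tan^2\phi_*\ge(\sqrt\Lambda-1)/2\ge c\,(e^{-\tau_0}-1).
\]

Next we construct a global solution. Fix one function $\psi$ as above and extend it by zero. On a large interval $[-L,L]$ it is a subsolution, and a constant close to $\pi/2$ is a supersolution.So there is a solution between them which vanishes at $\pm L$; it is positive inside the interval. By the upper bound just proved, a subsequence converges as $L\to\infty$ to a solution $\phi\ge\psi$ on $\mathbb R$ with values in $(0,\pi/2)$. For $\tau>0$ it is convex and bounded, and so, by (\ref{ode}), it decreases to $0$. It therefore coincides with the solution in (\ref{TW}) for some $\gamma>0$. By real analyticity, (\ref{TW}) then holds for all $s>0$.

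It remains to see that $\gamma=1$. The norm of $K_\nu$ on $L^2(0,s)$ increases continuously from $0$ to $1$. If $\gamma>1$, the determinant vanishes for some $s$, contradicting (\ref{TW}). If $\gamma<1$, its logarithm is at least $-\gamma(1-\gamma)^{-1}{\rm tr}\,K_\nu=-O(s)$. But (\ref{TW}) and the lower bound in (\ref{bounds}) show that it is at most $-cs^2$ for large $s$. $\Box$

\medskip
From now on $\gamma=1$. Put $w=\cos^2\phi$ and $W=w/r$. Then
\be\label{energy}
(\ln D_\nu)''=-s^2(1-w),\qquad
(\ln D_\nu)'=\frac{(s-\nu)^2}2-\frac{\nu s(W-1)^2}{2W}+\frac{(\phi')^2}2 .
\ee
The first identity is (\ref{TW}). In the second, both sides vanish at $s=0$, and their derivatives agree by (\ref{ode}).

\medskip
\noindent{\it The range $\nu<s$.}
With $L=w'/w$, we have $(\phi')^2=wL^2/(4(1-w))$, and (\ref{ode}) becomes
\be\label{weq}
1-W^{-2}=\frac{r^2}{\nu^2}\Big[\frac{L'}{2(1-w)}+\frac{L^2}{4(1-w)^2}\Big].
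\ee
This equation has a unique formal solution $W=1+\sum_{j\ge1}\nu^{-2j}V_j(r)$, with $V_1=r^2/(8(1-r)^2)$. By induction, $V_j$ is rational, is $O(r^{2j})$ at $0$, is bounded at $\infty$, and its only pole is $r=1$, of order at most $3j-1$.

Substitute this series in the second formula (\ref{energy}). The result is
\[
\frac{(s-\nu)^2}2+\frac r{8(1-r)}+\sum_{j\ge2}\nu^{2-2j}E_j(r),\qquad E_j'=V_j/r .
\]
The rational function $E_j$, $j\ge2$, is $O(r^{2j-1})$ at $0$ and $O(1/r)$ at $\infty$. Its only pole is $r=1$, of order at most $3j-2$. The form $E_j\,dr/r$ thus has no residues, and
\[
f_j(r)=\int_0^rE_j(t)\,dt/t
\]
is rational, bounded at $\infty$, and has the properties stated in Theorem 2. In particular $f_2$ is a multiple of $r^3/(1-r)^3$. Equation (\ref{weq}) gives $V_2=\frac{27}{128}r^4+O(r^5)$, so the multiple is $3/128$.

Let $\tilde w$ be the formal solution truncated after $V_M$, and let $\tilde v=\frac12\ln(1/\tilde w-1)$. Fix a point $\tau_0<0$ at which $X$ is large. Write $\tau=\tau_0+a\sigma$, where $a=(1-e^{\tau_0})/2$ and $|\sigma|\le1$. On this interval $r$, $1-r$, and $X$ change by bounded factors, and $x\le-9$. Below, $X$ denotes its value at $\tau_0$. Since $\nu^{-2j}V_j=O((1-r)X^{-2j})$, we have the following:
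\begin{itemize}
\item $e^{2\tilde v}$ is comparable to $(1-r)/r$, and so is $e^{2v}$, by Lemma \ref{crude};
\item $d\tilde v/d\sigma=O(1)$;
\item $\tilde v$ satisfies (\ref{veq}), multiplied by $a^2$, with an error $O(X^{-2M})$.
\end{itemize}
Let $E=v-\tilde v$ or $E=\tilde v-v$. Then $|E|\le C_1$. Wherever $E>0$, the monotonicity in (\ref{veq}) gives
\[
E_{\sigma\sigma}\ge cX^2E-C\big(|E_\sigma|+E_\sigma^2\big)-CX^{-2M}.
\]
For a small constant $\varepsilon$, a large constant $C_2$, and large $X$, the function
\[
\bar E=C_1\frac{\cosh\varepsilon X\sigma}{\cosh\varepsilon X}+C_2X^{-2M-2}
\]
satisfies the strict opposite inequality, and $\bar E\ge E$ at $\sigma=\pm1$. So $E-\bar E$ cannot have a positive maximum. Taking $\sigma=0$, we conclude that
\be\label{werr}
v-\tilde v=O(X^{-2M-2}),\qquad s^2(w-\tilde w)=O\big(r(1-r)^{-2}X^{-2M}\big).
\ee

For fixed $\nu$ and $s\to\infty$, (\ref{ode}) gives $\phi''=O(s^2)$. Interpolating between this bound and (\ref{werr}), we see that $\phi'\to0$. Hence $(\ln D_\nu)'-(s-\nu)^2/2\to0$ by (\ref{energy}). We now integrate the first formula (\ref{energy}) twice from $s=\infty$. As $s$ grows, $r$ and $1/(1-r)$ decrease, and $d\ln X/d\ln s\ge1/(1-r)$. So each integration of the error in (\ref{werr}) gains a factor $1-r$. This proves (\ref{outer}), except that $g(\nu)$ is replaced by $g(\nu)+\epsilon(\nu)$, with an unknown $\epsilon(\nu)$ independent of $s$ and $M$.

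\medskip
\noindent{\it The range $\nu\approx s$.}
Put $\phi=\sqrt{2h}\,y$. Equation (\ref{ode}) becomes
\be\label{yeq}
y_{xx}=(2h)^{-3/2}\Phi(\sqrt{2h}\,y,hx)=xy+2y^3+\sum_{j\ge1}h^jP_j(x,y),
\ee
where $P_j$ is a combination of the monomials $x^iy^{2(j+1-i)+1}$. We seek a formal solution $\sum h^jy_j$ with $y_j\in\mathcal S^{j+1/2}$. At each step we must solve $\mathcal Ly_j=Y_j$, where $Y_j\in\mathcal S^{j+3/2}$ is known and
\[
\mathcal L=-\partial_x^2+x+6y_0^2 .
\]
The potential of $\mathcal L$ grows linearly at both ends, and $\mathcal Ly_0=4y_0^3>0$. Pairing the ground state of $\mathcal L$ with $y_0$ shows that the lowest eigenvalue is positive. So $\mathcal L$ is invertible on the Schwartz class. At $-\infty$ the potential is asymptotic to $2|x|$, and the equation for $y_j$ has a formal solution in the powers $|x|^{j+1/2-3k}$. Subtracting a function of $\mathcal S^{j+1/2}$ with this expansion leaves a Schwartz right-hand side. This constructs $y_j$.

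Let $h$ be small, $R=h^{-1/4}$, and $|x|\le2R$. By Lemma \ref{crude}, $0<y\le C(1+|x|)^{1/2}$, and $y\ge c|x|^{1/2}$ for $x\le-9$. Given $N$, a sufficiently long partial sum $\tilde y$ of the formal solution satisfies (\ref{yeq}) up to $O(h^N)$. The difference $E=y-\tilde y$ then obeys $E_{xx}=QE+O(h^N)$, where
\[
Q=x+2(y^2+yy_0+y_0^2)+O(h^{1/2})\ge Q_0-Ch^{1/2},\qquad Q_0=x+2y_0^2+c(-x-9)_+ .
\]
Note that $Q_0\ge c|x|-C$. So $Q\ge1$ for $R/2\le|x|\le2R$, and the maximum principle on these two intervals gives $E(\pm R)=O(h^N)$.

Next, $(-\partial_x^2+Q_0)y_0$ is nonnegative and not identically zero. As for $\mathcal L$, the operator $-\partial_x^2+Q_0$ is therefore positive definite. For small $h$, the form of $-\partial_x^2+Q$ on $H^1_0(-R,R)$ is then bounded below by $c\|\cdot\|_{H^1}^2$. Apply this to $E$ minus the linear function with the same values at $\pm R$. We obtain $E=O(R^2h^N)$ for $|x|\le R$.

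For $x\ge2$ and small $h$, the inequality $\Phi\ge\phi(1-e^{-2\tau})$ gives $y_{xx}\ge y$. Since $y$ is bounded, $y(x)\le y(x_1)e^{x_1-x}$ for $x\ge x_1\ge2$. By (\ref{energy}),
\[
\partial_x^2\ln D_\nu=-\frac{e^{-2hx}}{2h}\sin^2(\sqrt{2h}\,y).
\]
The case $x_1=2$ yields (\ref{tail}). The case $x_1=R$ shows that the range $x>R$ contributes less than any power of $h$ to $\ln D_\nu$.

Substitution of $\sum h^jy_j$ turns the right-hand side of the last display into a series $\sum h^jU_j$, with $U_j\in\mathcal S^{j+1}$ and $U_0=-y_0^2$. Define
\[
u_j(x)=\int_x^\infty(t-x)U_j(t)\,dt .
\]
These functions have the stated properties, and $u_j=O((1+|x|)^{j+3})$. Integrating twice, with $N$ large, we obtain (\ref{inner}).

\medskip
\noindent{\it The constant.}
We show that $\epsilon(\nu)=0$. The tool is the Toda relation
\be\label{toda}
D_{\nu+1}D_{\nu-1}=D_\nu^2\,\big(1+s^{-2}(\ln D_\nu)''\big),\qquad \nu>0 .
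\ee
It is well known for integer $\nu$ (see, e.g., \cite{FW}); here is a proof in general. Let $\vartheta=s\,d/ds$, write $q_\nu=\sin\phi$, and consider the system
\[
\vartheta q=\nu q-s(1-q^2)p,\qquad \vartheta p=-(\nu+1)p+s(1-p^2)q .
\]
Eliminating $p$ gives (\ref{ode}) for $\arcsin q$. Eliminating $q$ gives the same equation, with order $\nu+1$, for $\arcsin p$. Take $p=q_{\nu+1}$ and define $q$ by the second equation. Then $q\sim(s/2)^\nu/\Gamma(1+\nu)$, so $q=q_\nu$. For $\nu\ge3/2$ the system now implies
\[
\vartheta(sq_\nu q_{\nu+1})=s^2(q_\nu^2-q_{\nu+1}^2),\qquad
\vartheta\ln(1-q_\nu^2)=sq_\nu q_{\nu+1}-sq_{\nu-1}q_\nu .
\]
By (\ref{TW}), the first identity means that $sq_\nu q_{\nu+1}=\vartheta\ln(D_{\nu+1}/D_\nu)$. Integrating the second from $s=0$ gives (\ref{toda}). Both sides of (\ref{toda}) are analytic in $\nu$, so it holds for all $\nu>0$.

Let $s\to\infty$ in (\ref{toda}). The last factor equals $w\sim\nu/s$, and $g(\nu+1)-2g(\nu)+g(\nu-1)=\ln\nu$. So $\epsilon$ is a linear function on each progression $\nu_0+\mathbb N$. On the integers this includes $\nu=0$, with $\epsilon(0)=0$, because $D_0=e^{-s^2/4}$.

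Recall Barnes' expansion, in which $B_{2j}$ are the Bernoulli numbers:
\be\label{barnes}
g(\nu)\sim\frac{\nu^2}2\ln\nu-\frac34\nu^2-\frac{\ln\nu}{12}+\zeta'(-1)+\sum_{j\ge2}\beta_j\nu^{2-2j},
\qquad\beta_j=\frac{B_{2j}}{2j(2j-2)} .
\ee
Fix a large negative $x$ and let $\nu\to\infty$, so that $X\to|x|^{3/2}/\sqrt2$. Comparing (\ref{inner}) with the version of (\ref{outer}) proved above, for $M=1$, we find
\[
\ln F(x)=-\frac{|x|^3}{12}-\frac18\ln|x|+\chi+\epsilon(\nu)+O(|x|^{-3})+o(1).
\]
Thus $\epsilon$ is bounded, hence constant, on each progression. Letting $x\to-\infty$ shows that the constant is the same for all progressions. Since $\epsilon(0)=0$, Theorem 2 is proved. $\Box$

\section{Proof of Theorem 1}

Let $d=1$. Then $\Delta_1=D_{1/2}D_{-1/2}$, and (\ref{toda}) gives $D_{-1/2}=wD_{1/2}^2/D_{3/2}$, with $w$ taken at $\nu=1/2$. By (\ref{outer}) and (\ref{werr}), $\ln\Delta_1$ has a complete expansion, which begins with
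\[
-\frac{s^2}2-\frac14\ln s+g(1/2)+g(-1/2).
\]
The constant is $\ln(\sqrt\pi\,G(1/2)^2)=\frac1{12}\ln2+3\zeta'(-1)$.

Now let $d\ge2$. With $\nu=l+d/2-1$, the multiplicity is a polynomial $m(\nu)=\sum_km_k\nu^k$. Namely, $m=2$ for $d=2$, and
\[
m(\nu)=\frac{2\nu}{(d-2)!}\prod_{i=1}^{d-3}\Big(\nu-\frac d2+1+i\Big),\qquad d\ge3 .
\]
Only powers $k$ of the same parity as $d$ occur, and
\be\label{mk}
m_{d-2}=\frac2{(d-2)!},\qquad m_{d-4}=-\frac{d-4}{12\,(d-4)!}\quad(d\ge4).
\ee
Below, $\nu$ runs over $\nu_0,\nu_0+1,\dots$, where $\nu_0=1$ for even $d$ and $\nu_0=1/2$ for odd $d$. The polynomial $m$ vanishes at those of these points which lie below $d/2-1$. Hence
\[
\ln\Delta_d(s)=-\delta_{d,2}\frac{s^2}4+\sum_\nu m(\nu)\ln D_\nu(s),
\]
where the first term accounts for $\nu=0$ in the plane.

We split the sum into three ranges, as is also done for hole probabilities of rotation-invariant planar ensembles \cite{Ch}. Fix a smooth function $\eta$, equal to $1$ on $(-\infty,1/2]$ and to $0$ on $[2,\infty)$, with $\int_0^\infty\ln t\,d\eta(t)=0$. Let
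\[
A=s^\alpha,\quad \tfrac14\le\alpha\le\tfrac12,\qquad\qquad R=s^\rho,\quad\tfrac1{12}\le\rho\le\tfrac18 .
\]
Insert in the sum the weights
\[
\eta_1=\eta(\nu/A),\qquad \eta_3=\eta(-x/R)\,{\bf 1}_{\nu>s/2},\qquad \eta_2=1-\eta_1-\eta_3 .
\]
We shall see that, up to $O(s^{-N})$ for any $N$, each of the three sums is a finite combination of terms
\be\label{terms}
s^aA^iR^l\times(1,\ \ln s,\ \ln A,\ \text{or }\ln R),\qquad 3a,\,i,\,l\in\mathbb Z,
\ee
with coefficients independent of $\alpha$ and $\rho$. The total does not depend on $\alpha$ or $\rho$. Compare two choices for which $1,\alpha,\rho,\alpha',\rho'$ are rationally independent. By uniqueness of asymptotic expansions, all terms containing $A$ or $R$ cancel, up to the order considered. It is therefore enough to find, in each sum, the terms free of $A$ and $R$.

We use two standard facts. First, suppose a summand is smooth, of polynomial size in $s$, and varies on a scale which is a positive power of $s$. Then Poisson summation replaces the sum by the integral, with an error smaller than any power of $s$. Second, if $\Psi(t)=\int^tf$, then
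\[
\int f(t)\eta(t/A)\,dt=-\int\Psi(Au)\,d\eta(u).
\]
Suppose $\Psi$ has an expansion in terms $t^i$ and $t^i\ln t$. By the normalization of $\eta$, the part of this integral which is free of $A$ is the constant term of $\Psi$. We call it the finite part, $\fp\int f$. Similarly, $\sum^*f(\nu)$ denotes the constant term in the expansion of $\sum f(\nu)\eta(\nu/A)$. By the Euler--Maclaurin formula,
\[
{\sum}^*\nu^k=\zeta(-k,\nu_0),\qquad {\sum}^*\nu^k\ln\nu=-\zeta'(-k,\nu_0),\qquad k\ge0 .
\]

\medskip
\noindent{\it Small $\nu$.}
For $\nu\le2A$ we expand (\ref{outer}) in powers of $1/s$. Define polynomials $p_n$, of degree at most $n$, by the formal identity
\[
-\frac18\ln(1-\nu/s)+\sum_{j\ge2}\nu^{2-2j}f_j(\nu/s)=\sum_{n\ge1}p_n(\nu)s^{-n}.
\]
Truncation after $n$ terms gives an error $O((A/s)^{n+1})$. In view of (\ref{barnes}), the first sum has the form (\ref{terms}). Together with the term $\nu=0$, it contributes
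\be\label{S1}
-\delta_{d,2}\frac{s^2}4+{\sum_\nu}^*m(\nu)\Big[-\frac{s^2}4+\nu s-\frac{\nu^2}2\ln s+g(\nu)\Big]
+\sum_{n\ge1}s^{-n}{\sum_\nu}^*m(\nu)p_n(\nu).
\ee

\medskip
\noindent{\it Intermediate $\nu$.}
On the support of $\eta_2$ we have $\nu\ge A/2$ and $X\ge cR^{3/2}$. So (\ref{outer}) and (\ref{barnes}) give, to any power of $s$,
\[
\begin{split}
\ln D_\nu\sim{}&\nu^2\Big(-\frac1{4r^2}+\frac1r+\frac{\ln r}2-\frac34\Big)
+\zeta'(-1)-\frac{\ln(sr)}{12}-\frac{\ln(1-r)}8\\
&+\sum_{j\ge2}\nu^{2-2j}\big(\beta_j+f_j(r)\big).
\end{split}
\]
Replace the sum over $\nu$ by an integral over $r$. The cutoff at $r=0$ is at the scale $A/s$. The cutoff at $r=1$ is at the scale $Rs^{-2/3}$ in the local coordinate
\[
\delta=-xs^{-2/3}=-2^{1/3}r^{2/3}\ln r .
\]
The terms in the first line are integrable on $(0,1)$. For the others, define $J_{kj},\lambda_{kj},\mu_{kj}$ by
\[
\int_a^{r(\delta)}r^{k+2-2j}\big(\beta_j+f_j(r)\big)dr
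\sim J_{kj}-\lambda_{kj}\ln a-\mu_{kj}\ln\delta+(\text{nonzero powers of $a$ or $\delta$})
\]
as $a\to0$ and $\delta\to0$, with $r(\delta)\to1$. Thus $\lambda_{kj}=\beta_j$ if $2j=k+3$, and $\lambda_{kj}=0$ otherwise, while
\[
\mu_{kj}=-{\rm Res}_{r=1}\,r^{k+2-2j}f_j(r)\in\mathbb Q .
\]
The second sum therefore has the form (\ref{terms}), and it contributes
\be\label{S2}
\begin{split}
\sum_km_k\Big[&-\frac{s^{k+3}}{(k+1)(k+2)(k+3)^2}\\
&+\frac{s^{k+1}}{k+1}\Big(\zeta'(-1)-\frac{\ln s}{12}+\frac1{12(k+1)}+\frac{H_{k+1}}8\Big)\\
&+\sum_{j\ge2}s^{k+3-2j}\Big(J_{kj}+\big(\lambda_{kj}+\tfrac23\mu_{kj}\big)\ln s\Big)\Big].
\end{split}
\ee

\medskip
\noindent{\it Large $\nu$.}
By (\ref{tail}), we may insert in the third sum the additional factor $\eta(x/R)$. Then $|x|\le2R\le h^{-1/4}$ for large $s$, and (\ref{inner}) applies. The summand varies on the scale $s^{1/3}$, so we pass to the integral.

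Put $h_0=(2s^2)^{-1/3}$. Then $\nu=se^\tau$, $h=h_0e^{-2\tau/3}$, and $h_0x=\tau e^{2\tau/3}$. Lagrange inversion gives
\[
\nu^kh^jd\nu=s^{k+1}\sum_{i\ge0}h_0^{i+j+1}\frac{\kappa^i}{i!}\,x^idx,\qquad
\kappa=k+1-\frac23(i+j+1).
\]
The functions $x^iu_j$ decay rapidly at $+\infty$ and have expansions at $-\infty$. So the third sum also has the form (\ref{terms}), and it contributes
\be\label{S3}
\sum_km_k\sum_{i,j\ge0}2^{-(i+j+1)/3}\,\frac{\kappa^i}{i!}\,s^{\kappa}\ \fp\int_{-\infty}^\infty x^iu_j(x)\,dx .
\ee

This proves that $\ln\Delta_d(s)$ is asymptotic to the sum of (\ref{S1}), (\ref{S2}), and (\ref{S3}).

\medskip
We now collect the terms. The term $s^{d+1}$ in (\ref{main}) comes from the first line of (\ref{S2}) with $k=d-2$. The second line, with $k=d-2$, contributes to order $s^{d-1}$. The only other term of that order is
\[
\frac{d-4}{12(d-1)}\,\frac{s^{d-1}}{(d-1)!}.
\]
For $d\ge4$ it comes from the first line of (\ref{S2}) with $k=d-4$, by (\ref{mk}). For $d=2$ and $d=3$ it comes from (\ref{S1}), where the terms in $s^2$ and $s$ add up to $-s/6$ and $-s^2/48$, respectively. The term $s^{d-5/3}$ is the one with $k=d-2$, $i=j=0$ in (\ref{S3}). All other growing terms are $O(s^{d-7/3})$.

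To find the constant we need $\sum^*mg$. Let $\hat m$ be the multiplicity polynomial in dimension $d+2$, so that $Z_d(z)=\sum_\nu\hat m(\nu)\nu^{-z}$. The second difference of $\hat m$ is $m$, and that of $g$ is $\ln\nu$. Hence
\[
m(\nu)g(\nu)-\hat m(\nu)\ln\nu=B(\nu)-B(\nu-1),\qquad
B(\nu)=\hat m(\nu+1)g(\nu)-\hat m(\nu)g(\nu+1).
\]
Moreover $B(\nu_0-1)=0$, because $g(0)=\hat m(0)=0$ for even $d$, and $\hat m(\pm1/2)=0$ for odd $d$. Multiply by $\eta(\nu/A)$, sum by parts, and replace the resulting sum by an integral. This gives
\[
{\sum_\nu}^*m(\nu)g(\nu)=-Z_d'(0)+e_d,
\]
where $e_d$ is the constant term in the expansion of $\int_{t-1}^tB(\nu)d\nu$ as $t\to\infty$. By (\ref{barnes}), $e_d\in\mathbb Q+\mathbb Q\,\zeta'(-1)$.

Let $d$ be even. Then $\hat m$ is even, and (\ref{barnes}) contains only even powers of $\nu$, some multiplied by $\ln\nu$. The expansions of $B(t-1/2)$ and of $\int_{t-1}^tB$ therefore contain only odd powers of $t$, and $e_d=0$. All $k$ are even, so the powers of $s$ in (\ref{S2}) are odd, and $\kappa\ne0$ in (\ref{S3}). The coefficient of $\ln s$ in (\ref{S1}) is $-\frac12\sum_km_k\zeta(-k-2)=0$. This proves (\ref{even}). For $d=2$ and $d=4$ we have $Z_2(z)=\zeta(z-2)$ and $Z_4(z)=(\zeta(z-4)-\zeta(z-2))/12$, which give the values in the introduction.

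Let $d\ge3$ be odd. Now $s^0$ occurs in (\ref{S2}) for $j=(k+3)/2$. It also occurs in (\ref{S3}), where $\kappa=0$ forces $i=0$ and $j=(3k+1)/2$. Therefore
\be\label{odd}
\begin{split}
b_d&=\sum_km_k\Big(-\frac12\zeta\big(-k-2,\tfrac12\big)+\beta_{(k+3)/2}+\frac23\mu_{k,(k+3)/2}\Big),\\
c_d&=-Z_d'(0)+e_d+\sum_km_k\Big(J_{k,(k+3)/2}+2^{-(k+1)/2}I_{(3k+1)/2}\Big).
\end{split}
\ee
For $d=3$ we have $m=2\nu$ and $\hat m=\nu^3/3-\nu/12$. Direct calculation gives
\[
\zeta\big(-3,\tfrac12\big)=-\frac7{960},\qquad \beta_2=-\frac1{240},\qquad
\mu_{12}=\frac3{128},\qquad J_{12}=\frac{41}{1024}+\frac{\ln2}{128},
\]
\[
-Z_3'(0)=\frac{7\zeta'(-3)-\zeta'(-1)}{24}-\frac{11\ln2}{2880},\qquad
e_3=\frac{\zeta'(-1)}{12}+\frac1{120},
\]
and (\ref{three}) follows. $\Box$

\medskip
\noindent{\bf Remark.}
The gap probability decreases when the gap is enlarged. Comparison with two balls thus shows that $-\ln\det(I-K)_{L^2(s\Omega)}$ is of exact order $s^{d+1}$ for every bounded nonempty open set $\Omega$. The finer terms rely on (\ref{prod}), and we do not obtain them for other shapes.

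\begin{thebibliography}{99}

\bibitem{BBD} J. Baik, R. Buckingham, J. DiFranco, Asymptotics of Tracy--Widom distributions and the total integral of a Painlev\'e II function, Comm. Math. Phys. 280 (2008).

\bibitem{Bo} F. Bornemann, Asymptotic expansions relating to the distribution of the length of longest increasing subsequences, Forum Math. Sigma 12 (2024).

\bibitem{BF} A. Borodin, P. J. Forrester, Increasing subsequences and the hard-to-soft edge transition in matrix ensembles, J. Phys. A 36 (2003).

\bibitem{BO} H. Brezis, L. Oswald, Remarks on sublinear elliptic equations, Nonlinear Anal. 10 (1986).

\bibitem{Ch} C. Charlier, Large gap asymptotics on annuli in the random normal matrix model, Math. Ann. 388 (2024).

\bibitem{DIK} P. Deift, A. Its, I. Krasovsky, Asymptotics of the Airy-kernel determinant, Comm. Math. Phys. 278 (2008).

\bibitem{DIKZ} P. Deift, A. Its, I. Krasovsky, X. Zhou, The Widom--Dyson constant for the gap probability in random matrix theory, J. Comput. Appl. Math. 202 (2007).

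\bibitem{DIZ} P. Deift, A. Its, X. Zhou, A Riemann--Hilbert approach to asymptotic problems arising in the theory of random matrix models, and also in the theory of integrable statistical mechanics, Ann. of Math. 146 (1997).

\bibitem{DKV} P. Deift, I. Krasovsky, J. Vasilevska, Asymptotics for a determinant with a confluent hypergeometric kernel, Int. Math. Res. Not. (2011).

\bibitem{DZ} P. Deift, X. Zhou, Asymptotics for the Painlev\'e II equation, Comm. Pure Appl. Math. 48 (1995).

\bibitem{Dy} F. J. Dyson, Fredholm determinants and inverse scattering problems, Comm. Math. Phys. 47 (1976).

\bibitem{E1} T. Ehrhardt, Dyson's constant in the asymptotics of the Fredholm determinant of the sine kernel, Comm. Math. Phys. 262 (2006).

\bibitem{E2} T. Ehrhardt, The asymptotics of a Bessel-kernel determinant which arises in random matrix theory, Adv. Math. 225 (2010).

\bibitem{FK} B. Fahs, I. Krasovsky, Sine-kernel determinant on two large intervals, arXiv:2003.08136.

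\bibitem{FW} P. J. Forrester, N. S. Witte, Application of the $\tau$-function theory of Painlev\'e equations to random matrices: PV, PIII, the LUE, JUE, and CUE, Comm. Pure Appl. Math. 55 (2002).

\bibitem{GLS} G. Gouraud, P. Le Doussal, G. Schehr, Hole probability for noninteracting fermions in a $d$-dimensional trap, EPL 137 (2022).

\bibitem{HM} S. P. Hastings, J. B. McLeod, A boundary value problem associated with the second Painlev\'e transcendent and the Korteweg--de Vries equation, Arch. Rational Mech. Anal. 73 (1980).

\bibitem{K} I. V. Krasovsky, Gap probability in the spectrum of random matrices and asymptotics of polynomials orthogonal on an arc of the unit circle, Int. Math. Res. Not. (2004).

\bibitem{LZ} J. Liu, L. Zhang, Large-gap asymptotics for $\beta$-ensembles, arXiv:2612.43767.

\bibitem{Sl} D. Slepian, Prolate spheroidal wave functions, Fourier analysis and uncertainty IV, Bell System Tech. J. 43 (1964).

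\bibitem{So} A. V. Sobolev, Pseudo-differential operators with discontinuous symbols: Widom's conjecture, Mem. Amer. Math. Soc. 222 (2013).

\bibitem{TSZ} S. Torquato, A. Scardicchio, C. E. Zachary, Point processes in arbitrary dimension from fermionic gases, random matrix theory, and number theory, J. Stat. Mech. (2008), P11019.

\bibitem{TWA} C. A. Tracy, H. Widom, Level-spacing distributions and the Airy kernel, Comm. Math. Phys. 159 (1994).

\bibitem{TW} C. A. Tracy, H. Widom, Level spacing distributions and the Bessel kernel, Comm. Math. Phys. 161 (1994).

\bibitem{W} H. Widom, The asymptotics of a continuous analogue of orthogonal polynomials, J. Approx. Theory 77 (1994).

\bibitem{X} T. Xu, Gap probabilities for the circular $\beta$-ensemble, arXiv:2612.48946.

\end{thebibliography}

\end{document}
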